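\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\allowdisplaybreaks
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The triangle and the decay of the open triangle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if critical percolation on a transitive graph satisfies the
triangle condition, then the open triangle at distance $R$ is $O(1/R)$. If the
graph has polynomial growth of degree $d$, then necessarily $d\ge7$, the open
triangle has order $R^{6-d}$ and the two-point function has order $R^{2-d}$.
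\end{abstract}
\maketitle

\section{Introduction}

Throughout, $G$ is an infinite, connected, locally finite, vertex-transitive
simple graph. We fix a vertex $o$, and write $|x|=\dist(o,x)$ and
$B_r=\{x:|x|\le r\}$. For bond percolation with parameter $p$, regard
$T_p(x,y)=\PP(x\leftrightarrow y)$ as a matrix. The \emph{triangle condition} of
Aizenman and Newman \cite{AN84} is
\[
T_p^3(o,o)<\infty ,
\]
and the \emph{open triangle condition} is $T_p^3(o,x)\to0$ as $|x|\to\infty$.
The first implies the second. This was shown by Barsky and Aizenman \cite{BA91}
for $\mathbb Z^d$ and by Kozma \cite{K09} for every $G$. Neither proof gives a
rate.

At $p_c$ the triangle condition determines the exponents of the cluster volume
\cite{AN84,BA91,H22}. Spatial decay has required more. The estimate
$T_{p_c}(o,x)\asymp|x|^{2-d}$ is known on $\mathbb Z^d$ for $d\ge11$, and on
sufficiently spread-out lattices for $d>6$, by the lace expansion
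\cite{HS90,HHS03,Ha08,FH17}; see \cite{DP24,DMPS26} for other approaches to
spread-out models. All of these need a small parameter. Blanc-Renaudie
\cite{B26} replaces the small parameter, on $\mathbb Z^d$ with $d>6$, by the
hypothesis that $T_p(o,x)\le C|x|^{2-d}$ at one $p$ sufficiently close to $p_c$
in terms of $C$. In a different direction, Hutchcroft \cite{H19,H20} obtained
exponential decay when $p<p_{2\to2}$, the threshold for boundedness of $T_p$ on
$\ell^2(G)$, and $p_c<p_{2\to2}$ was recently proved for all nonamenable $G$
\cite{O26}.

Here we show that the triangle condition by itself determines the decay. Recall
that by the theorems of Gromov and Trofimov \cite[Theorem 5.11]{W00}, either
$|B_r|\asymp r^d$ for an integer $d$, or $|B_r|/r^d\to\infty$ for every $d$.

\begin{thm*}
Suppose that $G$ satisfies the triangle condition at $p$.
\begin{enumerate}
\item If $p=p_c$ and $|B_r|\asymp r^d$, then $d\ge7$, and for every integer
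$1\le k<d/2$,
\[
T_p^k(o,x)\asymp(1+|x|)^{2k-d}.
\]
\item If $p=p_c$ and $G$ has superpolynomial growth, then for every $k\ge1$,
$T_p^k(o,x)$ decays faster than any power of $|x|$.
\item For every $q<p$ the matrix $T_q$ is bounded on $\ell^2(G)$, and for every
$k\ge 1$, $T_q^k(o,x)$ decays exponentially in $|x|$.
\end{enumerate}
In particular, the triangle condition at $p_c$ implies that
$T_{p_c}^3(o,x)\le C/(1+|x|)$.
\end{thm*}

The last bound is optimal, since it is attained by spread-out lattices in
dimension $7$. Part (1) also shows that the critical triangle condition fails on
every lattice of dimension $d\le6$. The hyperscaling inequalities of
\cite{CC87,T87} show that the exponents cannot all be mean-field when $d<6$, but
I do not know an earlier proof that the triangle diverges on $\mathbb Z^6$.
For $d>6$, the case $k=1$ makes the triangle condition equivalent to the
two-point estimate usually assumed in high-dimensional percolation.

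Several ideas below have precedents. The use of operators comes from
\cite{K09,H19}. Viewing a path as a Markov chain of subcritical clusters, with
the interaction between consecutive clusters retained, is the central idea of
\cite{B26}. Comparison with a random walk, scale by scale, appears in
\cite{DP24,DMPS26}. Lemma \ref{lem:exit} adapts a last-exit argument of
\cite{H22}. The additional ingredients here are the almost monotone quantity of
Lemma \ref{lem:second} and the operator recursion of Lemmas \ref{lem:ric} and
\ref{lem:walk}, none of which needs an initial decay estimate. Kozma's theorem
is used as an input.

\section{The proof}

We begin with a heuristic. Russo's formula expresses the derivative of $T$ in
terms of two clusters meeting at a closed edge. If they were independent we
would have $T'=TAT$, with $A$ the adjacency matrix. Then $T$ would be the Green
function of a killed random walk, and the theorem would follow.

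The difficulty is that the two clusters repel each other near the edge, and the
triangle condition does not make this effect small. It does make the interaction
between \emph{non-consecutive} members of a chain of clusters small, with errors
that are summable over dyadic scales. The chain therefore resembles a reversible
Markov chain. Reversibility prevents it from spreading faster than diffusively
(\S\ref{sec:upper}), and mixing prevents it from spreading more slowly
(\S\ref{sec:lower}).

\subsection{Preliminaries}

Write $p=1-e^{-\beta}$ and index everything by $\beta$. Let $T_c=T_{\beta_c}$,
let $D$ be the degree, and let $K_x$ be the cluster of $x$. For a finite set $S$,
let $\partial S$ be the set of oriented edges $(u,v)$ with $u\in S$, $v\notin S$.
A superscript $S$ refers to percolation on $G\setminus S$, so that $T^S(v,y)=0$
if $v$ or $y$ is in $S$.

A \emph{kernel} is a matrix invariant under $\mathrm{Aut}(G)$. We put
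$\tr X=X(o,o)$, $\|X\|_1=\sum_y|X(o,y)|$ and $X[\psi]=\sum_yX(o,y)\psi(o,y)$, and
$\|X\|$ is the operator norm. The kernel $X_{>r}$ is $X$ restricted to pairs at
distance greater than $r$, and similarly for $X_{\le r}$, etc. Between matrices,
$\le$ and $\lesssim$ are entrywise, while $\preceq$ is the operator order.
Implicit constants may depend on $G$ and on the exponents involved, but not on
the varying parameters, vertices or fields. Put
$\chi_\beta=\|T_\beta\|_1$ and $\mu_\beta=T_\beta/\chi_\beta$.

We use the BK and Harris inequalities and Russo's formula \cite{G99}. From
\cite{AN84} we use that $T_\beta$ is positive semidefinite, so that
$T_\beta^k(x,y)\le\tr T_\beta^k$ for $\beta\le\beta_c$, and the tree-graph
inequality
\[
\PP(y,z\in K_x)\le\sum_wT(x,w)T(w,y)T(w,z).
\]
As $\beta\uparrow\beta_c$ we have $T_\beta\uparrow T_c$ and
$\chi_\beta\uparrow\infty$. Below $\beta_c$ the cluster volume has an exponential
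tail \cite{AV08}, which justifies all differentiations. In particular
\begin{equation}\label{eq:russo}
T'(x,y)=\E\sum_{(u,v)\in\partial K_x}T^{K_x}(v,y)\le(TAT)(x,y).
\end{equation}

\begin{lem}\label{lem:exit}
Suppose the triangle condition holds at $\beta_1$. Put $\bar T=T_{\beta_1}$ and
$H_r(w,u)=\bar T(w,u)\,(\bar T\,\bar T_{\ge r})(w,u)$. The row and column sums of
$H_r$ are at most $\tr\bar T^3$, and tend to $0$ as $r\to\infty$. Moreover
\begin{equation}\label{eq:exit}
T^2\le|B_r|\,T'+TH_0+TH_rAT,
\end{equation}
where $T$ is the two-point matrix at $\beta\le\beta_1$ of a finite subgraph, or
of $G$ if also $\beta<\beta_c$.
\end{lem}

\begin{proof}
The row and column sums are tails of the triangle sum. Let $K=K_x$, so that
$T^2(x,y)=\E\sum_{z\in K}T(z,y)$. By the tree-graph inequality,
\[
\E\Big[\one_{u\in K}\sum_{z\in K}T_{\ge r}(z,u)\Big]\le(TH_r)(x,u).
\]
With $r=0$ and $u=y$, this bounds the contribution of the event $y\in K$. If
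$y\notin K$, decompose a path from $z$ to $y$, in an independent configuration,
at its last exit from $K$. This gives
$T(z,y)\le\sum_{(u,v)\in\partial K}T(z,u)T^K(v,y)$. Now use
$\sum_{z\in K}T(z,u)\le|B_r|+\sum_{z\in K}T_{\ge r}(z,u)$ and \eqref{eq:russo}.
\end{proof}

\begin{defn*}
For $R\ge1$, we call $\beta$ \emph{$R$-localized} if there is a kernel $N\ge0$
with $\|N\|_1\le50$ such that
$e^{\dist(x,y)/R}\,T_\beta(x,y)\le(NT_\beta)(x,y)$ for all $x,y$.
\end{defn*}

The first statement of the next lemma is essentially in \cite{H20}.

\begin{lem}\label{lem:crude}
If $\|T_\beta\|<\infty$, then every power of $T_\beta$ decays exponentially.
Every $\beta<\beta_c$ is $C\chi_\beta^2$-localized.
\end{lem}

\begin{proof}
Splitting an open path at each of its vertices and using BK gives
$rT_{\ge r}\le T^2$. Splitting it at its first exit from a ball gives the
Simon--Lieb inequality $T\le T_{\le r}+\Phi T$, with $\Phi=T_{=r}A$. In either of
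our two norms, $\|\Phi\|\le1/2e$ when $r=\lceil2eD\|T\|^2\rceil$. Iterating,
$e^{\dist/(r+1)}T\le NT$, where $N=e\sum_{n\ge0}(e\Phi)^n$ has norm at most $2e$.
Finally $e^{\dist/(r+1)}T^k\le(NT)^k$.
\end{proof}

\begin{proof}[Proof of part (3)]
Let $\beta_1$ correspond to $p$, and choose $r$ with $\|H_rA\|\le\frac12$. Let
$\lambda(\beta)$ be the Perron eigenvalue of the two-point matrix of a finite
connected subgraph. Testing \eqref{eq:exit} on its eigenvector gives
$\frac12\lambda^2\le|B_r|\lambda'+\|H_0\|\lambda$. Since $\lambda$ is increasing
and finite on $(0,\beta_1]$,
\[
\lambda(\beta)\le\max\{4\|H_0\|,\ 4|B_r|/(\beta_1-\beta)\}.
\]
Exhaust $G$ by finite subgraphs and apply Lemma \ref{lem:crude}.
\end{proof}

If $G$ is nonunimodular then it is nonamenable \cite[Chapter 8]{LP16}, so it has
exponential growth, and $\|T_c\|<\infty$ by \cite[Theorem 2.9]{H19}. Part (2)
then follows from Lemma \ref{lem:crude}. \emph{From now on $G$ is unimodular and
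satisfies the triangle condition at $\beta_c$}; in particular $\beta_c<\infty$.
The mass transport principle \cite{LP16} makes $\tr$ cyclic and gives
$\|X\|\le\|X\|_1=\|X^*\|_1$. All parameters will be at least
$\beta_0=\beta_c/2$. Then $AT_\beta\lesssim T_\beta$ and
$T_\beta A\lesssim T_\beta$ by the Harris inequality, and we use this without
comment to absorb edges into diagrams. Put
\[
\nabla(r)=\sup_{|x|\ge r}T_c^3(o,x),\quad\nabla=\nabla(0),\quad
\square_\beta=\tr(T_\beta^2T_c^2),\quad\delta_\beta=\square_\beta/\chi_\beta .
\]
By \cite{K09}, $\nabla(r)\to0$. Note that $1\le\square_\beta\le\chi_\beta\nabla$,
and that for kernels $N\ge0$,
\begin{equation}\label{eq:insert}
\tr(T_cT_\beta NT_\beta T_c)\le\|N\|_1\square_\beta .
\end{equation}

Take $\beta_1=\beta_c$ in Lemma \ref{lem:exit}, and $r$ with
$D\|H_r\|_1\le\frac12$. The row sums of \eqref{eq:exit} give
$\frac12\chi^2\le|B_r|\chi'+\nabla\chi$, and \eqref{eq:russo} gives
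$\chi'\le D\chi^2$. Thus we recover the estimate of \cite{AN84},
\begin{equation}\label{eq:chi}
\chi_\beta\asymp(\beta_c-\beta)^{-1}.
\end{equation}
If instead we multiply \eqref{eq:exit} by $T_c^2$, take traces and use
\eqref{eq:insert}, we get
$\frac12\square_\beta\le|B_r|\tr(T_\beta'T_c^2)+\nabla^2$. Hence
\begin{equation}\label{eq:int}
\int_{\beta_0}^{\beta_c}\square_\beta\,d\beta<\infty .
\end{equation}
Since $\square_\beta$ is increasing, \eqref{eq:chi} and \eqref{eq:int} show that
$\delta_\beta\to0$ as $\beta\uparrow\beta_c$.

\subsection{Sprinkling}

Let $a\le b<\beta_c$, and put $t=b-a$ and $\ell=1+tD\chi_b$. By \eqref{eq:chi},
$t\lesssim1/\chi_a$ and $\ell\lesssim\chi_b/\chi_a$. We obtain percolation at $b$
from percolation at $a$ by adding an independent Poisson$(t)$ number of open
\emph{sprinkled} copies of each edge. Clusters $K_x$ and $K_x^S$ are always taken
at level $a$. Given $K_o=S$, the other clusters are those of percolation on
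$G\setminus S$. Let $\chi^S(v)=\sum_yT_b^S(v,y)$. By BK,
\begin{equation}\label{eq:off}
0\le\chi^S(v)-\chi^{S\cup S'}(v)\le\chi_b\,(T_b\one_{S'})(v).
\end{equation}
For a finite set $S$ define
\begin{gather*}
g_S(y)=\one_S(y)+t\sum_{(u,v)\in\partial S}T_b^S(v,y),\qquad
\rho_S(u)=\one_S(u)\sum_{v\sim u}\chi^S(v),\\
w_S=\one_S+t\rho_S,\qquad h(S)=\sum_yg_S(y)=\sum_uw_S(u).
\end{gather*}
Then $w_S\le\ell\one_S$ and $h(S)\le\ell|S|$. For disjoint $S,S'$ we have
$g_{S\cup S'}\le g_S+g_{S'}$, and by \eqref{eq:off},
\begin{equation}\label{eq:defect}
0\le\rho_S(u)-\rho_{S\cup S'}(u)\lesssim\chi_b\,(T_b\one_{S'})(u)
\qquad(u\in S).
\end{equation}

\begin{lem}\label{lem:renew}
Let $S$ be finite, possibly empty, and let $v\notin S$. Then
$\E g_{K_v^S}(y)\ge T_b^S(v,y)$ for all $y$, and
\[
\xi(S,v):=\E h(K_v^S)-\chi^S(v)\lesssim
\chi_b\big(t\,(T_aT_b\one_S)(v)+t^2\chi_a\square_a\big).
\]
\end{lem}

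\begin{proof}
Condition on $K=K_v^S$. For $y\notin K$, let $Y$ count the sprinkled edges
$(u,x)\in\partial K$ such that $x$ is connected to $y$ at level $b$ off $S\cup K$.
Then $v$ is connected to $y$ at level $b$ off $S$ exactly when $Y\ge1$. Also
$\E Y=t\sum_{(u,x)\in\partial K}T_b^{S\cup K}(x,y)\le g_K(y)$, which proves the
first claim. For the second, use $\PP(Y\ge1)\ge\E Y-\E Y(Y-1)$ and sum over $y$.
By \eqref{eq:off} and the tree-graph inequality, the total loss is at most a
constant times
\[
t\chi_b\sum_{u\in K}(T_b\one_S)(u)+t^2\chi_b\sum_{u,u'\in K}T_b^2(u,u').
\]
Average over $K\subset K_v$, using the tree-graph inequality again.
\end{proof}

For an invariant function $X$ of finite sets, let
$\av X=\E[X(K_o)/|K_o|]$, the sum of $X$ over clusters per vertex. By mass
transport, $\av{\sum_{u\in S}X(S,u)}=\E X(K_o,o)$. For functions $Z,Z'$ of finite
sets, whose values are paired by a symmetric bilinear form, put
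\[
\mathcal AZ(S)=\sum_{(u,v)\in\partial S}\E Z(K_v^S),\qquad
[Z,Z']=\sum_{v\sim o}\E\big[Z(K_o)\cdot Z'(K_v);\,K_o\ne K_v\big].
\]
When the pairings are invariant, mass transport gives
$[Z,Z']=[Z',Z]=\av{Z\cdot\mathcal AZ'}$.

\begin{defn*}
A \emph{field} is a map $f$ from $G$ to a real Hilbert space such that
$f(x)\cdot f(y)$ is invariant. We write $\psi_f(x,y)=|f(x)-f(y)|^2$.
\end{defn*}

\subsection{Spreading is at most diffusive}\label{sec:upper}

\begin{lem}\label{lem:second}
Let $f$ be a field with $\psi=\psi_f\le\dist^2$. If every $a\in[\beta_0,b]$ is
$R_a$-localized, then
\[
T_b[\psi]\lesssim\chi_b^2\Big(1+\int_{\beta_0}^b\delta_aR_a^2\,da\Big).
\]
\end{lem}

\begin{proof}
Pair summable functions on $G$ by $(\nu,\nu')=\sum_{x,y}\nu(x)\nu'(y)\psi(x,y)$.
Keep $b$ fixed, so that $\rho_S$ does not depend on $a$, and define
\[
J(a)=\av{(\one_S,\one_S)}-t^2\av{(\rho_S,\rho_S)}+t\,[w,w].
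\]
Then $J(b)=T_b[\psi]$, and $J(\beta_0)\lesssim\chi_b^2$ by Lemma \ref{lem:crude}.
It suffices to show that $J'(a)\lesssim\chi_b^2\delta_aR_a^2$.

\emph{The derivative.} If $X$ does not depend on $a$, Russo's formula and mass
transport give
\[
\frac d{da}\av X=\frac12\sum_{v\sim o}
\E\big[X(K_o\cup K_v)-X(K_o)-X(K_v);\,K_o\ne K_v\big].
\]
So the first term of $J$ has derivative $[\one,\one]$. Let
$\sigma=\rho_{K_o}+\rho_{K_v}-\rho_{K_o\cup K_v}\ge0$. As $\psi\ge0$, the
derivative of the second term is at most
$2t\av{(\rho_S,\rho_S)}-t^2[\rho,\rho]+E_1$, where
\[
E_1=t^2\sum_{v\sim o}\E\big[(\sigma,\rho_{K_o}+\rho_{K_v});\,K_o\ne K_v\big].
\]

In the third term, the explicit dependence on $t$ contributes
$-[w,w]-2t[\rho,w]$. Opening an edge between $K_o$ and $K_v$ removes a
nonnegative term, which we may ignore. Opening an edge between $K_o$ and a third
cluster $K_{v'}$ adds at most $(w_{K_{v'}},w_{K_v})$, and likewise with $o$ and
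$v$ exchanged. So the remaining contribution is at most
\begin{equation}\label{eq:three}
2t\,\Big\langle\!\!\Big\langle\sum_{(u,v),(u',v')\in\partial S}
\E\big[(w_{K_v^S},w_{K_{v'}^S});\,K_v^S\ne K_{v'}^S\big]
\Big\rangle\!\!\Big\rangle .
\end{equation}
Given $K_v^S=S'\not\ni v'$, the other cluster has the law of
$K^-=K_{v'}^{S\cup S'}$. In a fresh configuration, $K^-\subset K^+=K_{v'}^S$,
and by \eqref{eq:defect},
\[
w_{K^-}(x)-w_{K^+}(x)\lesssim\ell\,\one_{x\in K^-}
\sum_{z\in K^+\setminus K^-}T_b(x,z).
\]
For such $x$ and $z$, take a simple open path from $v'$ to $x$ in $K^-$, and a
simple open path from $v'$ to $z$ in $K^+$. After its last visit to the first
path, say at $y$, the second path must visit some $y'\in S'$. By BK,
\[
\E\big[w_{K^-}(x)-w_{K^+}(x)\big]\lesssim\ell\sum_{y,z}\sum_{y'\in S'}
T_a(v',y)T_a(y,x)T_a(y,y')T_a(y',z)T_b(x,z).
\]
Put $\kappa_S=\mathcal Aw(S)$. Applying the tree-graph inequality to $S'$, we find
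that \eqref{eq:three} is at most $2t\av{(\kappa_S,\kappa_S)}+E_2$, where
\begin{multline*}
E_2\lesssim t\ell^2\sum
\big(T_a(o,u')T_a(u',y)T_a(y,y')T_a(y',s)T_a(s,o)\big)\\
\times\big(T_a(y,x)T_b(x,z)T_a(z,y')\big)\,T_a(s,x')\,\psi(x,x'),
\end{multline*}
the sum being over all vertices other than $o$ that appear.

Now $[\one,\one]-t^2[\rho,\rho]-[w,w]=-2t[\rho,w]$, and
$[\rho,w]=\av{(\rho_S,\kappa_S)}$. The main terms therefore form a square:
\[
J'(a)\le E_1+E_2+E_3,\qquad E_3=2t\av{(\kappa_S-\rho_S,\kappa_S-\rho_S)}.
\]

\emph{The square.} The function $\nu=\kappa_S-\rho_S$ has total mass
$m=\sum_{(u,v)\in\partial S}\xi(S,v)\ge0$. Since $\psi$ is a squared Hilbert
distance, $(\nu_0,\nu_0)\le0$ whenever $\nu_0$ has total mass zero. Taking
$\nu_0=\nu-m\one_u$ gives $(\nu,\nu)\le2m(\nu,\one_u)\le2m(\kappa_S,\one_u)$ for
every vertex $u$. Averaging over $u$,
\[
(\nu,\nu)\le2\sum_{(u,v)\in\partial S}\xi(S,v)\,(\kappa_S,\one_u).
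\]
Since $\kappa_S\lesssim\ell\,T_a\one_S$, Lemma \ref{lem:renew} yields
\[
E_3\lesssim t\ell\chi_b\,\E\sum_{u'\in K_o}\sum_xT_a(u',x)\psi(o,x)
\Big(t\sum_{z\in K_o}(T_aT_b)(o,z)+t^2\chi_a\square_a\Big).
\]
Also, by \eqref{eq:defect} and symmetry,
\[
E_1\lesssim t^2\chi_b^2\sum_{v\sim o}\E\Big[\sum_{u\in K_o,\,z\in K_v}\
\sum_{x\in K_o\cup K_v}T_b(u,z)\psi(u,x);\,K_o\ne K_v\Big].
\]

\emph{The diagrams.} First replace $\psi$ by $1$. By BK and the tree-graph
inequality, the sum in $E_1$ is bounded by a loop $\tr(T_a^3T_b)\le\square_a$
with one dangling $T_a$-line. The first sum in $E_3$ is bounded by the same loop
with a dangling path of two $T_a$-lines, and the second by that path alone. Each
dangling line contributes $\chi_a$. In $E_2$ we use $T_aT_bT_a\le\nabla$, which
leaves a loop $\tr T_a^5\le\chi_a\square_a$ and one dangling line. The three
bounds are thus
\[
t^2\chi_b^2\chi_a\square_a,\qquad t\ell^2\nabla\chi_a^2\square_a,\qquad
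t\ell\chi_b\chi_a^2(t+t^2\chi_a)\square_a ,
\]
and each is $\lesssim\chi_b^2\delta_a$.

Now restore $\psi$. In each diagram its two arguments are joined by a path of at
most four $T_a$-lines, so $\psi$ is at most a constant times the sum of their
squared lengths. By localization and symmetry, both
$\dist^2\cdot T_a\lesssim R_a^2NT_a$ and $\dist^2\cdot T_a\lesssim R_a^2T_aN^*$.
So, at the cost of a factor $R_a^2$, we must insert $N$ or $N^*$ at one end of one
$T_a$-line, and we may choose the end. On a dangling line this costs $\|N\|_1$.
In a loop $T_a^3T_b$ we insert it between two $T_a$-lines, bound the other two
lines by $T_c$, and use \eqref{eq:insert}. In $E_2$ we use
$NT_aT_bT_a\le\|N\|_1\nabla$ or $\tr(NT_a^5)\le\|N\|_1\tr T_a^5$. In all cases the
previous bounds change only by a constant.
\end{proof}

\begin{lem}\label{lem:loc}
If $|B_r|\asymp r^d$, then every $\beta\in[\beta_0,\beta_c)$ is
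$C\sqrt{\chi_\beta}$-localized, and $d\ge7$.
\end{lem}

\begin{proof}
Fix $b_*<\beta_c$. By Lemma \ref{lem:crude} there is an $M$ such that every
$a\in[\beta_0,b_*]$ is $M\sqrt{\chi_a}$-localized. We show that $M$ can be halved
whenever $M\ge M_0$, with $M_0$ independent of $b_*$. Let $b\le b_*$ and
$R=\frac12M\sqrt{\chi_b}$, and let $L$ be a large constant. If
$\chi_b\le L\chi_{\beta_0}$, Lemma \ref{lem:crude} suffices for large $M_0$.
Otherwise choose $a$ with $\chi_a=\chi_b/L$.

Consider the $\ell^2(G)$-valued field
$f(x)=(2|B_R|)^{-1/2}(R/2-\dist(x,\cdot))_+$. It has $\psi_f\le\dist^2$, and
$\psi_f\gtrsim R^2$ at distances greater than $R$. Apply Lemma \ref{lem:second},
using Lemma \ref{lem:crude} below some $a_0$ and the hypothesis above it. We get
\[
\|(T_b)_{>R}\|_1\lesssim\chi_b\Big(\frac{C(a_0)}{M^2}
+\int_{a_0}^{\beta_c}\square_\beta\,d\beta\Big).
\]
By \eqref{eq:int}, choosing first $a_0$ and then $M_0$, we may assume that
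$\|(T_b)_{>R}\|_1\le\chi_b/L^2$.

Let $W_x$ be the set reached from $x$ by paths open at level $b$ whose sprinkled
edges all start within distance $R$ of $x$. Let
$U(x,u)=\PP(u\in W_x)\one_{\dist(x,u)>R}$. An open path can leave $W_x$ only
through a sprinkled edge starting farther than $R$ from $x$. Given $W_x$, these
edges and the edges off $W_x$ have their original law. Decomposing at the last
exit, we obtain the first of
\[
T_b\le(T_b)_{\le R}+U+tUAT_b,\qquad U\le(T_b)_{>R},\qquad
U\le T_a+t\,(T_b)_{\le R}AT_a .
\]
The second is clear, and the third is BK at the last sprinkled edge of a path.

Write $\tilde X=e^{\dist/R}X$, and let $N$ witness the localization of $a$. The
radius for $a$ is $2R/\sqrt L$, so
$(\tilde T_a)_{>R}\le e^{1-\sqrt L/2}NT_a$. Use the second inequality up to
distance $3R$. Beyond that distance use the third, in which the $T_a$-line must
then be longer than $R$. This gives
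\[
\tilde U\le e^3(T_b)_{>R}+N'T_a,\qquad N'=e^{1-\sqrt L/2}(I+e^2tT_bA)N .
\]
Here $\|N'\|_1\lesssim Le^{-\sqrt L/2}$ and
$\|t\tilde U\tilde A\|_1\lesssim1/L+\|N'\|_1$. Fix $L$ so that both norms are at
most $\frac12$. Iterating the first inequality,
\[
\tilde T_b\le\sum_{n\ge0}(t\tilde U\tilde A)^n(e^3I+N')\,T_b .
\]
The kernel in front of $T_b$ has mass less than $50$, so $b$ is $R$-localized.
This proves the first claim.

It follows that $\sum_x\mu_\beta^n(o,x)e^{|x|/(C\sqrt{\chi_\beta})}\le50^n$. So
$\mu_\beta^n$ gives mass at least $\frac12$ to a ball of radius
$O(n\sqrt{\chi_\beta})$, and by Cauchy--Schwarz,
\begin{equation}\label{eq:diag}
\tr\mu_\beta^{2n}\gtrsim n^{-d}\chi_\beta^{-d/2},\qquad\text{uniformly in }n\ge1.
\end{equation}
In particular $\square_\beta\ge\tr T_\beta^4\gtrsim\chi_\beta^{4-d/2}$. By
\eqref{eq:chi} and \eqref{eq:int}, this forces $d>6$.
\end{proof}

\subsection{Spreading is at least diffusive}\label{sec:lower}

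If $f$ is a field and $\|X\|_1<\infty$, then $Xf$ is a field. Let $\mathcal H_f$
be the completion of the space of these fields under
$\langle f',f''\rangle=f'(o)\cdot f''(o)$. By mass transport, $X$ acts on
$\mathcal H_f$ with norm at most $\|X\|_1$, and its adjoint is its transpose. If
$X$ is symmetric and stochastic then
$\langle f,(1-X)f\rangle=\frac12X[\psi_f]$. Also $0\preceq\mu_\beta\preceq1$,
because $\langle f,T_\beta f\rangle=\av{|f(S)|^2}$, where
$f(S)=\sum_{x\in S}f(x)$. An inequality between quadratic forms that holds for all
fields is an operator inequality on every $\mathcal H_f$. Put
\[
\eta_\beta=\inf_{r\ge1}\big(\nabla(r)+|B_r|^3\delta_\beta^{1/6}\big),
\]
which tends to $0$ as $\beta\uparrow\beta_c$.

\begin{lem}\label{lem:ric}
Suppose $\chi_{b_2}=2\chi_{b_1}$, with $b_2$ sufficiently close to $\beta_c$. On
every $\mathcal H_f$,
\[
\big\|\mu_{b_2}-\mu_{b_1}(2-\mu_{b_1})^{-1}\big\|\lesssim\eta_{b_2}.
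\]
\end{lem}

\begin{proof}
Let $\eta=\eta_{b_2}$ and $L=\delta_{b_2}^{-1/3}\ge4$, and choose $a$ with
$\chi_a=\chi_{b_2}/L$. Then $\chi_a\ge L^2$ and $\delta_a\le L^{-2}$. For the
first two steps, $b$ is either $b_1$ or $b_2$. Thus $t\asymp1/\chi_a$, the lower
bound coming from $\chi'\le D\chi^2$, and $\ell\lesssim L$. Let $f$ be a field
with $|f|=1$, and put
\[
F(S)=\sum_yg_S(y)f(y),\qquad\varphi(S)=F(S)/h(S),\qquad|\varphi|\le1 .
\]

\emph{Step 1: adjacent clusters have similar $\varphi$.} Let
$\xi(S)=t\sum_{(u,v)\in\partial S}\xi(S,v)$. By Lemma \ref{lem:renew},
\begin{equation}\label{eq:harm}
t\mathcal Ah=h-|S|+\xi,\qquad t\mathcal AF=F-f(S)+\xi_f,\qquad|\xi_f|\le\xi .
\end{equation}
The same lemma and the tree-graph inequality give
$\E\xi(K_o)\lesssim\chi_b\delta_a$, and hence $\av{h\xi}\lesssim\chi_b/L$.
Therefore
\[
t\big([h|\varphi|^2,h]-[F,F]\big)
=\av{F\cdot f(S)-h|\varphi|^2|S|+h|\varphi|^2\xi-F\cdot\xi_f}
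\le\av{h|S|+2h\xi}\lesssim\chi_b .
\]
The left side is $\frac t2$ times the sum in \eqref{eq:adj} below, with the
difference squared. Since $[h,h]\le D\ell^2\chi_a^2\lesssim\chi_b^2$,
Cauchy--Schwarz gives
\begin{equation}\label{eq:adj}
\sum_{v\sim o}\E\big[h(K_o)h(K_v)\,|\varphi(K_o)-\varphi(K_v)|;\,K_o\ne K_v\big]
\lesssim\chi_b^2L^{-1/2}.
\end{equation}

\emph{Step 2: mixing.} We claim that
\begin{equation}\label{eq:mix}
\E\big[h(K_o)\,|\varphi(K_o)-\mu_bf(o)|\big]\lesssim\chi_b\eta .
\end{equation}
Fix $r$ and let $B=B_r$. We prove the claim with $\nabla(r)+|B|^3L^{-1/2}$ in
place of $\eta$. This is trivial if $\chi_a\le2|B|$, so assume otherwise. The
Simon--Lieb inequality gives
$\chi_a\le|B|+D\chi_a\sum_{|v|=r}\PP_a(o\leftrightarrow v\text{ in }B)$. So there
is a $v$ with $|v|=r$ and
$\pi:=\PP_a(o\leftrightarrow v\text{ in }B)\gtrsim1/|B|$.

Fix a finite set $S\ni o$ with $v\notin S$, and put
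$Z(S')=F(S')-h(S')\varphi(S)=\sum_yg_{S'}(y)(f(y)-\varphi(S))$. For disjoint
$S',S''$, the function $g_{S'}+g_{S''}-g_{S'\cup S''}$ is nonnegative, and
\eqref{eq:defect} bounds its mass. Hence
\begin{equation}\label{eq:add}
|Z(S')|\le|Z(S'\cup S'')|+|Z(S'')|+CL\sum_{y\in S',\,z\in S''}T_b(y,z).
\end{equation}
Condition on $K_v^S=S'$. Any path from $o$ to $v$ has a segment from $S$ to $S'$
whose interior avoids both sets, and the edges off $S\cup S'$ are still
unconditioned. So with probability at least $\pi$ there is an edge
$(u,x)\in\partial S$ with $u\in B$ such that either $K_x^S=S'$, or some closed
edge inside $B$ joins $K_x^S$ to $S'$.

In the second case apply \eqref{eq:add} with $S''=K_x^S$. Opening the joining edge
turns $K_x^S$ into $S'\cup S''$, and changes probabilities by a bounded factor.
By BK, the last sum in \eqref{eq:add} has expectation at most
$(T_aT_bT_a)(v,x)\le\nabla$ on the event that the two clusters are distinct.
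Summing over the two edges,
\[
\pi\,\E|Z(K_v^S)|\lesssim|B|\sum_{(u,x)\in\partial S,\ u\in B}\E|Z(K_x^S)|
+|B|^2L .
\]
Now take $S=K_o$, multiply by $h(K_o)$, and average over the event $v\notin K_o$.
Since $K_u=K_o$, each $u\in B$ contributes at most the left side of
\eqref{eq:adj}. As $L\chi_b\lesssim\chi_b^2L^{-1/2}$, the average of
$h(K_o)\E|Z(K_v^{K_o})|$ is $\lesssim|B|^3\chi_b^2L^{-1/2}$.

By Lemma \ref{lem:renew} and \eqref{eq:off},
\[
\chi_b|\mu_bf(v)-\varphi(S)|\le\E|Z(K_v^S)|+2\xi(S,v)+2\chi_b(T_b\one_S)(v).
\]
If $v\in S$, the last term alone is an upper bound, and we set the other two to
zero. The tree-graph inequality gives
\begin{align*}
\E[h(K_o)(T_b\one_{K_o})(v)]&\le\ell\chi_a(T_a^2T_b)(o,v)\lesssim\chi_b\nabla(r),\\
\E[h(K_o)\xi(K_o,v)]&\lesssim\chi_b^2\big(t\,(T_a^2T_bT_a)(o,v)
+t^2\chi_a\square_a\big)\lesssim\chi_b^2\delta_a ,
\end{align*}
where $(T_a^2T_bT_a)(o,v)\le\square_a$ by Cauchy--Schwarz. This proves
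\eqref{eq:mix} with $\mu_bf(v)$ in place of $\mu_bf(o)$. Finally, Lemma
\ref{lem:renew} with $S=\emptyset$ gives
\begin{equation}\label{eq:mean}
\E F(K_o)=T_bf(o)+O(\chi_b\delta_a),\qquad\E h(K_o)=\chi_b+O(\chi_b\delta_a).
\end{equation}
So the bound just proved also controls $\chi_b|\mu_bf(o)-\mu_bf(v)|$, and
\eqref{eq:mix} follows.

\emph{Step 3: a resolvent identity.} Use the index $i$ for objects built from
$b_i$, and let $\chi=\chi_{b_1}$. Expand $\av{F_1\cdot F_2}$ by \eqref{eq:harm},
first in one factor and then in the other, and subtract. By mass transport
$\av{F_i\cdot f(S)}=\E F_i(K_o)\cdot f(o)$, so \eqref{eq:mean} gives
\[
\chi\langle f,(2\mu_2-\mu_1)f\rangle=(b_2-b_1)[F_1,F_2]+O(\chi/L).
\]
For a constant field this reads $\chi=(b_2-b_1)[h_1,h_2]+O(\chi/L)$.

In $[F_1,F_2]$, replace $\varphi_1(K_o)$ by $\mu_1f(o)$. Then replace
$\varphi_2(K_v)$ by $\varphi_2(K_o)$, and this by $\mu_2f(o)$. We have
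$h_1\le h_2$, and $\E[h_2(K_v);K_v\ne K_o\mid K_o]\lesssim\chi$. So by
\eqref{eq:adj} and \eqref{eq:mix},
\[
[F_1,F_2]=[h_1,h_2]\,\langle\mu_1f,\mu_2f\rangle+O(\chi^2\eta).
\]
Since $b_2-b_1\lesssim1/\chi$, we conclude that
$\langle f,(2\mu_2-\mu_1)f\rangle=\langle\mu_1f,\mu_2f\rangle+O(\eta)$ for all
unit fields. Put $V=1-\mu_1/2\succeq\frac12$ and
$Y=\mu_2-\mu_1(2-\mu_1)^{-1}$. We have shown that $\|VY+YV\|\lesssim\eta$. The
lemma follows from $Y=\int_0^\infty e^{-sV}(VY+YV)e^{-sV}ds$.
\end{proof}

The error in Lemma \ref{lem:ric} is additive, so a direct iteration would lose
the slowly varying modes. The point of allowing all fields is that the error can
be made multiplicative. Let $\Delta=1-A/D$ and $\Gamma_\tau=(1+\tau\Delta)^{-1}$.
This is the law of continuous-time random walk at an independent exponential time
of mean $\tau$.

\begin{lem}\label{lem:walk}
As $\beta\uparrow\beta_c$, there are $\theta_\beta\to0$ and
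$\tau_\beta=\chi_\beta^{1-o(1)}$ such that, on every $\mathcal H_f$,
\begin{equation}\label{eq:walk}
1-\mu_\beta\succeq(1-\theta_\beta)(1-\Gamma_{\tau_\beta}).
\end{equation}
If $\eta_\beta\lesssim\chi_\beta^{-c}$ for some $c>0$, we may take
$\tau_\beta\asymp\chi_\beta$.
\end{lem}

\begin{proof}
Let $\psi=\psi_f$. Summing $\psi(y,z)\le2\psi(o,y)+2\psi(o,z)$ against
$\mu_\beta(o,y)A(y,z)$ gives $A[\psi]\lesssim\mu_\beta[\psi]$. Since
$1-\Gamma_\tau\preceq\tau\Delta$, \eqref{eq:walk} holds for all $\beta$ with
$\theta=0$ and a small constant $\tau=\tau_0$.

Next, for $\tau\ge\tau_0$,
\begin{equation}\label{eq:hj}
\Gamma_\tau[\psi^2]\lesssim\Gamma_\tau[\psi]^2 .
\end{equation}
This is the standard argument of Hoffmann-J{\o}rgensen. Normalize
$\Gamma_\tau[\psi]=1$. Since $\Delta\preceq C(1-\Gamma_\tau)$, one step of the
walk changes $f$ by at most a constant $C_1$. At the exponential time, the
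displacement of $f$ exceeds $2$ with probability at most $\frac14$. By the strong
Markov property and lack of memory, the probability that it exceeds $4$ at some
earlier time is at most $\frac14/\frac34=\frac13$. Restarting, it exceeds
$n(4+C_1)$ with probability at most $3^{-n}$, which proves \eqref{eq:hj}.

Suppose that \eqref{eq:walk} holds at $b_1$ with $\theta\le\frac12$ and
$\tau\ge\tau_0$. Let $\chi_{b_2}=2\chi_{b_1}$ and $\eta=\eta_{b_2}$. With
$E=1-\mu_{b_1}$ we have $1-\mu_{b_1}(2-\mu_{b_1})^{-1}=2E(1+E)^{-1}$, which is
operator monotone in $E$. So Lemma \ref{lem:ric} gives
\[
1-\mu_{b_2}\succeq(1-\theta')(1-\Gamma_{\tau'})-C\eta,\qquad
\theta'=\frac\theta{2-\theta},\quad\tau'=(2-\theta)\tau .
\]
Take any field, normalized so that $\Gamma_{\tau'}[\psi]=1$. For $\lambda>0$, the
kernel $e^{-\lambda\psi}$ is positive semidefinite by Schoenberg's theorem, so it
is the matrix of inner products of a unit field. Apply the last inequality to that
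field and use \eqref{eq:hj}:
\[
\lambda\mu_{b_2}[\psi]\ge\mu_{b_2}[1-e^{-\lambda\psi}]
\ge(1-\theta')(\lambda-C\lambda^2)-C\eta .
\]
With $\lambda=\sqrt\eta$, this shows that \eqref{eq:walk} holds at $b_2$ with
parameters $\frac23\theta+C\sqrt\eta$ and $(2-\theta)\tau$.

Choose $\chi_*$ so that this $C\sqrt\eta$ is at most $\frac16$ whenever
$\chi\ge\chi_*$. We reach any $\beta$ near $\beta_c$ by doubling $\chi$
repeatedly, starting in $[\chi_*,2\chi_*)$ with parameters $0$ and $\tau_0$. Along
the way $\theta_j\le\frac12$ and $\theta_j\to0$, uniformly in the starting point,
and $\tau_j=\tau_02^j\prod_{i<j}(1-\theta_i/2)$. If $\eta\lesssim\chi^{-c}$, then
$\sum_j\theta_j$ is bounded.
\end{proof}

\subsection{Conclusion}

\begin{lem}\label{lem:poly}
Suppose that $|B_r|\gtrsim r^d$, that $\tau_\beta\gtrsim\chi_\beta^{d'/d}$ with
$0<d'\le d$, and that every $s\in[\beta_0,\beta_c)$ is $R_s$-localized. Then
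$\tr T_\beta^n\lesssim\chi_\beta^{n-d'/2}$ for every integer $n\ge d$. Moreover,
for every $k\ge1$ and $\beta\le\beta_c$,
\begin{equation}\label{eq:point}
T_\beta^k(o,x)\lesssim e^{-c|x|}
+\int_{\beta_0}^\beta\chi_s^{k+1-d'/2}e^{-|x|/(2R_s)}\,ds .
\end{equation}
\end{lem}

\begin{proof}
Fix a small $\alpha>0$, and let $\beta$ be so close to $\beta_c$ that
$\theta_\beta\le\alpha$. Let $\Pi$ be the spectral projection of $\mu_\beta$ on
$\ell^2(G)$ for the interval $(3\alpha,1]$. Apply \eqref{eq:walk} to the field
$x\mapsto\Pi\one_x$, and use
$\Gamma_\tau\preceq\alpha+e^{1-\alpha\tau\Delta}$. We get
\[
3\alpha\tr\Pi\le\tr(\Pi\mu_\beta)\le2\alpha\tr\Pi+e\tr e^{-\alpha\tau_\beta\Delta}.
\]
On a transitive graph with $|B_r|\gtrsim r^d$, the return probability
$\tr e^{-s\Delta}$ is $O(s^{-d/2})$ \cite[Corollary 14.5]{W00}. Hence
$\tr\Pi\le C_\alpha\chi_\beta^{-d'/2}$. By \eqref{eq:russo},
\[
(\tr T^n)'\le nD\tr T^{n+1}\le3nD\alpha\chi\tr T^n+C_\alpha\chi^{n+1-d'/2}.
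\]
By \eqref{eq:chi} we can choose $\alpha$ so that
$3nD\alpha\chi_\beta\le\frac14(\beta_c-\beta)^{-1}$. Multiply by
$(\beta_c-\beta)^{1/4}$ and integrate. Since $n-d'/2>\frac14$, this gives the
first claim.

Take $n\ge\max(d,k)$. In $T_s^{2n}(o,x)=\sum_zT_s^n(o,z)T_s^n(z,x)$, one of the
two factors spans a distance of at least $|x|/2$. So
\[
T_s^{2n}(o,x)\le2\|(T_s^n)_{\ge|x|/2}\|_1\tr T_s^n
\lesssim\chi_s^{2n-d'/2}e^{-|x|/(2R_s)}.
\]
By \eqref{eq:russo}, $(T^j)'\lesssim T^{j+1}$. Integrating repeatedly,
\[
T_\beta^k\lesssim\sum_{j=k}^{2n-1}T_{\beta_0}^j
+\int_{\beta_0}^\beta(\beta-s)^{2n-k-1}T_s^{2n}\,ds .
\]
Now use Lemma \ref{lem:crude} for the sum, and $\beta-s\lesssim1/\chi_s$ for the
integral.
\end{proof}

\begin{proof}[Proof of parts (1) and (2)]
By Lemma \ref{lem:walk}, Lemma \ref{lem:poly} applies with every $d'<d$. Taking
$R_s=C\chi_s^2$ and using \eqref{eq:chi}, we get
$T_c^k(o,x)\lesssim(1+|x|)^{k/2-d'/4}$ when $k<d'/2$. For superpolynomial growth
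$d'$ is arbitrary, which proves part (2).

Suppose now that $|B_r|\asymp r^d$. By Lemma \ref{lem:loc}, $d\ge7$ and we may
take $R_s=C\sqrt{\chi_s}$. Then \eqref{eq:point} gives
\begin{equation}\label{eq:up}
T_c^k(o,x)\lesssim(1+|x|)^{2k-d'}\qquad(k<d'/2).
\end{equation}
In particular $\nabla(r)\lesssim r^{-1/2}$. So, for every $r\ge 1$,
\[
\delta_\beta\le\sum_x\mu_\beta(o,x)T_c^3(x,o)\lesssim r^d/\chi_\beta+r^{-1/2}.
\]
Thus $\delta_\beta$, and with it $\eta_\beta$, is bounded by a negative power of
$\chi_\beta$. By Lemma \ref{lem:walk}, $\tau_\beta\asymp\chi_\beta$, and we may
repeat the argument with $d'=d$. Now \eqref{eq:up} is the upper bound of part (1).
For every $k\ge1$, \eqref{eq:point} also gives
\begin{equation}\label{eq:offdiag}
T_\beta^k(o,z)\lesssim r^{2k-d}\qquad\text{when }\chi_\beta\asymp r^2
\text{ and }|z|\ge r/3 .
\end{equation}

For the lower bound we may assume that $r=|x|$ is large. We first treat a high
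power of $T$. Choose $\beta$ with $\chi_\beta=r^2$, and drop it from the notation.
For any field $f$, write $f=\Gamma_\tau f+(1-\Gamma_\tau)f$. Both
$\|(1-\Gamma_\tau)f\|^2$ and
$\tau\langle\Gamma_\tau f,\Delta\Gamma_\tau f\rangle$ are at most
$\langle f,(1-\Gamma_\tau)f\rangle$. Summing the increments of $\Gamma_\tau f$
along a geodesic and using \eqref{eq:walk},
\[
\psi_f(o,x)\lesssim(1+r^2/\tau)\langle f,(1-\Gamma_\tau)f\rangle
\lesssim\langle f,(1-\mu)f\rangle .
\]
For the field $f(y)=\mu^n\one_y$ this reads
\[
\tr\mu^{2n}-\mu^{2n}(o,x)\le C_2\big(\tr\mu^{2n}-\tr\mu^{2n+1}\big),
\]
with $C_2$ independent of $n$. The sequence $\tr\mu^j$ is decreasing, and
$\tr\mu^{2d}\lesssim\chi^{-d/2}$. By \eqref{eq:diag} it cannot continue to
decrease geometrically. So for some $n\ge d$, bounded independently of $x$, the
right side is at most $\frac12\tr\mu^{2n}$. For this $n$, \eqref{eq:diag} gives
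$T_\beta^{2n}(o,x)\gtrsim r^{4n-d}$.

We now lower the power one step at a time. Suppose that
$T_\beta^{k+1}(o,x)\gtrsim r^{2k+2-d}$, where $k\ge1$ and $\chi_\beta\asymp r^2$.
Let $\chi_{\beta'}=2\chi_\beta$. For $s\in[\beta,\beta']$ and any $j$,
multiplying \eqref{eq:exit} by $T_s^{k-1}$ gives
\[
T_s^{k+1}\le|B_j|\,(T_s^k)'+T_sH_0T_s^{k-1}+T_sH_j(AT_s^k).
\]
Evaluate this at $(o,x)$. In each of the last two products, one of the three
factors spans a distance of at least $r/3$. Bound that factor pointwise and the
other two by their masses. For powers of $T_s$ we have \eqref{eq:offdiag}, and by
\eqref{eq:up}, $H_j\le H_0\lesssim r^{6-2d}$ at such distances. The two products
together are therefore
\[
\lesssim\big(r^{-2}+\|H_j\|_1+r^{6-d}\big)\,r^{2k+2-d}.
\]
For a large constant $j$ and all large $r$, this is at most half of the left side.
Hence $(T_s^k)'(o,x)\gtrsim r^{2k+2-d}$. Since $\beta'-\beta\gtrsim r^{-2}$, we get
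$T_{\beta'}^k(o,x)\gtrsim r^{2k-d}$. A bounded number of these steps reaches every
$k<d/2$, and $T_c^k\ge T_{\beta'}^k$. This completes the proof.
\end{proof}

\noindent\emph{Closing remark.} Two questions remain open. First, a folk
conjecture recorded in \cite{K10} says that the critical triangle condition holds
whenever the triangle built from the random walk Green function is finite, that
is, whenever $|B_r|\gtrsim r^7$. The theorem shows that this growth condition is
necessary, and does not address its sufficiency. Second, by part (3) the triangle
condition can hold only for $p\le p_{2\to2}$. On amenable graphs
$p_{2\to2}=p_c$, so the theorem gives a rate wherever \cite{K09} gives
convergence. On nonamenable graphs it does so except at the single value
$p=p_{2\to2}$.

\end{document}
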